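\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\RR}{\mathcal R}
\newcommand{\XX}{\mathcal X}
\newcommand{\HH}{\mathcal H}
\newcommand{\EE}{\mathcal E}
\newcommand{\CC}{\mathcal C}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\fg}{(\varphi,\Gamma)}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newenvironment{pf}{\medskip\noindent{\it Proof --- \ }}{\hfill\nobreak$\Box$\par\bigbreak}

\begin{document}

\title[Selmer groups along the infinite fern]{Ranks of Selmer groups along the infinite fern}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the central Bloch-Kato Selmer group of $\Sym^{m_1}f_1\otimes\dots\otimes\Sym^{m_d}f_d$, where the $f_i$ are newforms and $m_1+\dots+m_d$ is odd. Under mild hypotheses, its rank for a single tuple $(f_i)$ is an upper bound for its rank for a positive proportion of all tuples of a fixed level, ordered by weight. We deduce that for every such tensor construction and every odd $p$, the $p$-adic Selmer rank is $0$ for a positive proportion of the tuples of a suitable level, and exactly $1$ for a positive proportion. This includes every odd symmetric power. The main tool is a bound, linear in the slope, for the height of the trianguline local condition at $p$.
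\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The following conventions are in force in the whole paper. The prime $p$ is odd, an embedding $\bar\Q\subset\bar\Q_p$ is fixed, $v(p)=1$ and $|p|=p^{-1}$. We write $E$ for a large enough finite extension of $\Q_p$. The cyclotomic character $\chi$ has Hodge-Tate weight $+1$; this sign is opposite to the one in \cite{Be}. A {\it newform} is cuspidal, of even weight $k\geq2$, and of trivial character. We let $V_f$ be the twist with determinant $\chi$ of the Galois representation of $f$. Its Hodge-Tate weights are $k/2$ and $1-k/2$.

We fix positive integers $m_1,\dots,m_d$ with odd sum $2\mu+1$. For a tuple of newforms $f=(f_1,\dots,f_d)$ we set
$$W_f=\big(\Sym^{m_1}V_{f_1}\otimes\dots\otimes\Sym^{m_d}V_{f_d}\big)(-\mu),\qquad h(f)=\dim H^1_f(\Q,W_f).$$
The representation $W_f\simeq W_f^*(1)$ is symplectic, of dimension $2n=\prod(m_i+1)$. The Bloch-Kato conjecture predicts that $h(f)$ is the order of its $L$-function at the center, so one expects $h(f)$ to be $0$ or $1$ for almost all $f$.

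\bigskip

Bella\"iche \cite{Be} showed that Selmer ranks are semi-continuous in trianguline families. Thanks to Pottharst \cite{Po}, Kedlaya-Pottharst-Xiao \cite{KPX} and Liu \cite{Li}, this applies to whole components of eigenvarieties. As a way of studying $h(f)$ for typical $f$, the result has two limitations. A given Coleman family contains only $O(T)$ of the roughly $T^2$ newforms of fixed level and weight at most $T$. And the points where the rank jumps are not controlled, a problem raised in \cite[Remark 1(v)]{Be}. A typical form has slope comparable to its weight, and semi-continuity alone allows all such forms to be jump points.

Our purpose is to prove a semi-continuity theorem which reaches a positive proportion of all newforms.

\begin{theorem}\label{main}
Let $f=(f_1,\dots,f_d)$ be newforms of levels $N_i$ prime to $p$. Assume that for each $i$:
\begin{itemize}
\item[(a)] the residual representation $\bar V_{f_i}$ is absolutely irreducible;
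\item[(b)] the restriction of $V_{f_i}$ to $G_{\Q_p}$ is not a direct sum of two characters;
\item[(c)] $f_i$ is special or supercuspidal at some prime.
\end{itemize}
Then there are an integer $\nu$ and a real $c>0$ with the following property. For every large $T$, at least $cT^{2d}$ tuples of newforms $g=(g_1,\dots,g_d)$, with $g_i$ of weight at most $T$, of level dividing $N_ip^{2\nu}$, and with $\bar V_{g_i}\simeq\bar V_{f_i}$, satisfy
$$h(g)\leq h(f).$$
If $H^1_f(\Q,W_f)\to H^1(\Q_p,W_f)$ is injective, one can also require that $h(g)\equiv h(f)\pmod 2$.
\end{theorem}

The forms $f_i$ are allowed to have complex multiplication, and then $h(f)$ can be computed. This gives an unconditional statement.

\begin{theorem}\label{appl}
Let $p$ be an odd prime, let $m_1,\dots,m_d$ be positive integers with odd sum, and let $r\in\{0,1\}$. There is an integer $N$ such that, among the $d$-tuples $g$ of newforms of levels dividing $N$ and weights at most $T$, the proportion of those with
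$$\dim H^1_f(\Q,W_g)=r$$
is bounded below by a positive constant when $T\to\infty$.
\end{theorem}

In particular, for every odd $m$, the central Selmer group of $\Sym^m g$ vanishes for a positive proportion of the newforms $g$ of a suitable level.

\begin{remark}
\begin{itemize}
\item[(i)] All but $O(T^{2d-1})$ of these tuples consist of forms without complex multiplication and of distinct weights. So Theorem~\ref{appl} is not a statement about degenerate tuples.
\item[(ii)] The level $N$ depends on $p$ and on the $m_i$, and the proportion we get is small. We do not prove the expected statement of density one. Nor do we prove the non-vanishing of the corresponding $L$-values.
\end{itemize}
\end{remark}

\bigskip

For $d=m_1=1$ and $r=0$, a result like Theorem~\ref{appl} follows from Kato's theorem \cite{Ka} and analytic non-vanishing theorems such as \cite{Luo}. Euler systems also bound the Selmer groups of symmetric cubes \cite{Wa,LZ} and of many polarized motives of minimal weight \cite{LTXZZ,Pe}. Those bounds assume that an $L$-value or a cycle class is non-zero, and the method of moments does not supply this for high symmetric powers. For a product of five forms, even the continuation of the $L$-function to the center is not known in general. Min \cite{Min} has obtained examples of vanishing for tensor constructions by means of congruences. We have found in the literature no result of positive proportion for $\Sym^m$ with $m\geq5$ odd, or for products of five or more forms.

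\bigskip

Here is an outline of the proof of Theorem~\ref{main}, for $d=1$. By ordinary semi-continuity, we move from $f$ to a Coleman family near the boundary of weight space, on which a determinant controlling the Selmer rank is bounded away from $0$. The point of weight $k$ of this family has a twin, with the same Galois representation up to twist, and of slope $k-O(1)$. By the theorem of Liu, Wan and Xiao \cite{LWX}, the twin lies on a curve $Y_k$ of bounded degree over a disc which does not depend on $k$. We show that on $Y_k$ the determinant, suitably normalized, is at most $p^{Ck}$ everywhere and at least $p^{-Ck}$ at the twin. Hence it can vanish on a whole fiber only for $O(k)$ of the weights that we consider. For $k\leq\epsilon T$, the curve $Y_k$ therefore carries $\gg T$ forms of weight at most $T$ and small Selmer rank. Summing over $k$ gives the theorem.

It is essential that the exponents be linear in $k$. The upper bound (Proposition~\ref{upper}) is the heart of the paper. It rests on the differential equation satisfied by a crystalline period, which shows that a period of slope $s$ is saturated in a quantitative way, with a loss of only $p^{O(s)}$ (Proposition~\ref{key}).

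\bigskip

{\bf Sources.} The passage to twin points is the infinite fern of Gouv\^ea and Mazur \cite{GM}. Newton and Thorne \cite{NT} used it near the boundary of weight space to propagate symmetric power functoriality. The boundary was applied to the parity of Selmer ranks in \cite{PX,LWX,JN}. The local condition at $p$ is Pottharst's. Our computations in rank one follow Colmez \cite{Co}, Berger \cite{Ber} and Nakamura \cite{Na}, with attention to the constants. The proof of Proposition~\ref{key} uses Clark's classical estimate at a regular singular point, and an interpolation in the spirit of van der Put's corona theorem.

\section{Formalism of the jumps of Selmer groups}

\subsection{A determinant}\label{det}

Let $S$ be a finite set of primes containing $p$, and $G_S$ the Galois group of the maximal extension of $\Q$ unramified outside $S$ and $\infty$. Let $\XX$ be a reduced affinoid over $E$, and $W\simeq W^*(1)$ a symplectic family of representations of $G_S$ of rank $2n$ over $\XX$. We assume that $H^0(\Q_p,W_x)=0$ for all $x\in\XX$.

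Local and global Galois cohomology are computed by perfect complexes compatible with base change (\cite[\S1]{Po}). By local duality, $\HH=H^1(\Q_p,W)$ is thus a vector bundle of rank $2n$ with fibers $H^1(\Q_p,W_x)$, and it carries a perfect symmetric pairing.

We say that $x$ is {\it classical} if $W_x\simeq W_g$ for a tuple of newforms $g$, and we then write $h(x)=h(g)$. In this case $W_x$ is pure of weight $-1$ at every $\ell\neq p$ (Deligne, Carayol), so $H^i(\Q_\ell,W_x)=0$ for all $i$. The Selmer group is therefore the inverse image in $H^1(G_S,W_x)$ of the $n$-dimensional space $H^1_f(\Q_p,W_x)$.

\begin{lemma}\label{minor}
Let $x_1$ be classical, and let $\omega_1$ be a basis of $\Lambda^nH^1_f(\Q_p,W_{x_1})$. There is a homogeneous polynomial function $\Phi$ on the bundle $\Lambda^n\HH$ with $\Phi(x_1,\omega_1)\neq0$ and with the following property. If $x$ is classical, $\omega\in\Lambda^nH^1_f(\Q_p,W_x)$ and $\Phi(x,\omega)\neq0$, then
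$$h(x)\leq h(x_1)\quad\text{and}\quad\dim H^2(G_S,W_x)\leq\dim H^2(G_S,W_{x_1}).$$
\end{lemma}

\begin{pf}
Represent the cohomology of $G_S$ by a complex of finite projective modules $P^0\to P^1\stackrel{u}{\to}P^2$ with $P^0$ and $P^1$ free. Represent the restriction to $G_{\Q_p}$ by a linear map $l:P^1\to\HH$. Consider
$$M(x,\omega):P^1_x\to P^2_x\oplus\Lambda^{n+1}\HH_x,\qquad z\mapsto(u(z),\,l(z)\wedge\omega).$$
For $x$ and $\omega$ as in the statement, the kernel contains all the cocycles that represent Selmer classes. It contains nothing else if $\omega\neq0$. Since $H^0(G_S,W_x)=0$, the rank of $M(x,\omega)$ is at most $\mathrm{rk}\,P^1-\mathrm{rk}\,P^0-h(x)$, with equality at $(x_1,\omega_1)$.

Embed $P^2$ and $\Lambda^{n+1}\HH$ as direct summands of free modules. Choose a minor of $M$ and a minor of $u$, each as large as possible among those that do not vanish at $(x_1,\omega_1)$. Their product is the required $\Phi$.
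\end{pf}

\subsection{Counting zeros}

\begin{lemma}\label{zeros}
Let $G$ be an analytic function on the polydisc $|X_1|,\dots,|X_d|\leq p$, with $|G|\leq1$. Let $H\geq1$, and assume that $|G|\geq p^{-H}$ at some point of $\Z_p^d$. For each $i$, let $I_i$ be a set of $L_i\geq4\cdot3^dH$ consecutive integers. Then $G$ is non-zero at no fewer than $2^{-d}L_1\cdots L_d$ points of $\prod I_i$.
\end{lemma}

\begin{pf}
We prove that if $d=1$ and $L\geq4H$, then $|G|\geq p^{-3H}$ on at least half of $I$. The lemma follows by applying this to each variable in turn.

Write $G=\sum g_lX^l$. We have $v(g_l)\geq l$ and $\min_l v(g_l)\leq H$. So $G$ has at most $H$ zeros $z_i$ in the closed unit disc, and $v(G(x))\leq H+\sum_iv(x-z_i)$ on that disc. For each $i$, remove from $I$ a point $x_i$ nearest to $z_i$. This removes at most $L/4$ points. The remaining points satisfy $v(x-z_i)\leq v(x-x_i)$, and
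$$\sum_{x\in I,\ x\neq x_i}v(x-x_i)\leq\frac{L-1}{p-1}\leq\frac L2.$$
Hence $\sum_iv(x-z_i)>2H$ for at most $L/4$ of them.
\end{pf}

\section{Trianguline $\fg$-modules of large slope}

\subsection{Notations}\label{not}

Let $\RR$ be the Robba ring in the variable $\pi$. Let $\RR^+$ and $\RR^\rho$ be its subrings of functions on $|\pi|<1$ and on $\rho\leq|\pi|<1$. We set $t=\log(1+\pi)$ and $\partial=(1+\pi)\,d/d\pi$. We identify $\Gamma$ with $\Z_p^*$, and fix a topological generator $\gamma$. The Lie algebra of $\Gamma$ acts through the usual operator $\nabla$, which is $t\partial$ on $\RR$.

For a character $\delta$ of $\Q_p^*$, the module $\RR(\delta)=\RR e_\delta$ has $\varphi e_\delta=\delta(p)e_\delta$ and $\gamma e_\delta=\delta(\gamma)e_\delta$. The {\it slope} of $\delta$ is $v(\delta(p))$, and its {\it weight} is its derivative at $1$. We extend $\chi$ to $\Q_p^*$ by $\chi(p)=1$.

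We compute the cohomology of a $\fg$-module $D$ with the complex $D\to D^2\to D$, where
$$d_1(y)=((\gamma-1)y,(\psi-1)y),\qquad d_2(a,b)=(\psi-1)a-(\gamma-1)b.$$
We use freely that, over an affinoid base, this complex is perfect, commutes with base change, and computes Galois cohomology when $D$ comes from a family of representations (\cite{KPX,Po}). Over a field, $\RR(\delta)$ has $H^0=H^2=0$ and $\dim H^1=1$, unless $\delta$ is {\it exceptional}, that is, of the form $a\mapsto a^{-i}$ or $a\mapsto a^{i+1}|a|$ with $i\geq0$.

We fix $\rho_0\in p^\Q$ with $p^{-1/(p-1)}<\rho_0<1$. We also fix a root of unity $\zeta\in E$ of order $p^\nu$ such that $z_0=\zeta-1$ satisfies $|z_0|>\rho_0$. The letter $A$ denotes an annulus $\rho_0\leq|\pi|\leq\rho$ containing $z_0$, and $|\ |_A$ is the supremum norm on it. The Gauss norm of radius $r$ is $|\ |_r$. The letter $C$ denotes positive constants that may change from line to line. {\it They never depend on the point under consideration, on its field of definition, or on its slope.}

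Let $D$ be a de Rham module defined over $\RR^{\rho_0}$ that becomes crystalline over $\Q_p(\zeta)$, and let $\hat D$ be its completion at $z_0$. We identify $D_\dR(D)$ with $\hat D[1/t]^{\nabla=0}$, filtered by the $t^i\hat D$. The Bloch-Kato exponential, which is functorial in $D$, is then computed as follows (\cite[\S2]{Na}). Suppose that $y\in D^{\rho_0}[1/t]$, that $d_1(y)$ has no poles, and that $y\equiv u\pmod{\hat D}$ with $u\in D_\dR(D)$. Then $\exp(u)$ is the class of $d_1(y)$. (The formula in {\it loc.\ cit.} requires the congruence at all levels above $\nu$. This is automatic here, because the polar parts of $y$ are $\Gamma$-invariant and compatible under normalized traces.)

\subsection{Modules of rank one}

We call $\delta$ {\it wild} if $|\delta(\gamma)\chi(\gamma)^i-1|\geq p^{-1}$ for all $i\in\Z$. A wild character is not exceptional, and $\gamma-1$ is bijective on $t^iE[t]e_\delta$ for every $i\in\Z$.

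Let $\delta$ be wild, and set $\alpha=\delta(p)$. We define a class $c_\delta\in H^1(\RR(\delta))$. If $|\alpha p^l|<1$, the series $\sum_{i\geq0}(\alpha\varphi)^i$ inverts $1-\alpha\varphi$ on $\pi^l\RR^+$ (\cite[Appendix]{Co}). Hence there is an $a\in\RR^+$, unique modulo $E[t]$, such that
$$(1-\alpha\varphi)a\equiv1+\pi\pmod{E[t]}.$$
Since $\psi(1+\pi)=0$, we have $(\psi-1)(ae_\delta)\in E[t]e_\delta$. So there is a unique $b\in E[t]$ such that $(ae_\delta,be_\delta)$ is a cocycle. Its class $c_\delta$ does not depend on $a$. The construction works over an affinoid base, so $c_\delta$ is analytic in $\delta$. When $|\alpha|<1$ we may take
\begin{equation}\label{std}
a=\sum_{i\geq0}\alpha^i(1+\pi)^{p^i},\qquad b=0,
\end{equation}
and then $|a|_A\leq1$.

\begin{lemma}\label{exp}
Let $\delta$ be wild, with $\delta|_\Gamma=\chi^k\eta$. Here $k\geq1$ is an integer, and $\eta$ has finite order and conductor $p^l$ with $1\leq l\leq\nu$. Then
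$$c_\delta=\pm\,\tau(\eta)\,(k-1)!\,(\alpha p^{-k})^{\nu-l}\exp(t^{-k}e_\delta),$$
where $\tau(\eta)\neq0$ depends only on $\eta$, $\zeta$ and $\gamma$.
\end{lemma}

\begin{pf}
Put $e_0=t^{-k}e_\delta$ and $\alpha_0=\alpha p^{-k}$. Choose $g\in\RR^+$ with $\partial^kg=a$. Then $(1-\alpha_0\varphi)g\equiv1+\pi$ modulo $E[t]$. Using the element $\nabla/(\gamma-1)$ of the distribution algebra of $\Gamma$, set
$$y=\frac{\nabla}{\gamma-1}\,(\nabla-1)\cdots(\nabla-k+1)\,(ge_0).$$
We have $(\gamma-1)y=t^k(\partial^kg)e_0=ae_\delta$. Moreover $(\psi-1)y$ lies in $E[t]e_0$, on which $\gamma-1$ is injective. So $(\psi-1)y=be_\delta$, and $d_1(y)$ represents $c_\delta$.

On polar parts at level $\nu$, the operator that defines $y$ kills the terms in $t^ie_0$ for $1\leq i<k$. On the term in $e_0$, it is $\pm(k-1)!/\log\chi(\gamma)$ times the projection on the $\Gamma$-invariants. That projection is the average over $u\in(\Z/p^\nu)^*$ of $\eta(u)g(\zeta^u-1)e_0$. Now
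$$g(\zeta^u-1)=\sum_{i=0}^{\nu-1}\alpha_0^i\,\zeta^{up^i}+\text{a constant}.$$
Only the term $i=\nu-l$ survives the average, and it gives a non-zero Gauss sum.
\end{pf}

\begin{lemma}\label{solve}
Let $\delta$ be wild, of slope $s>0$. For every $g\in\RR^{\rho_0}$ there are $a,b\in\RR^{\rho_0}$ such that $d_2(ae_\delta,be_\delta)=ge_\delta$ and
$$|a|_A,\ |b|_A\leq p^{C(s+1)}|g|_A\quad\text{for every }A.$$
The constant $C$ depends only on $\rho_0$.
\end{lemma}

\begin{pf}
We have to solve $(\alpha^{-1}\psi-1)a-(\delta(\gamma)\gamma-1)b=g$. If $g\in\RR^+$, we take $a=\sum_{i\geq1}(\alpha\varphi)^ig$ and $b=0$. Then $|a|_A\leq|g|_A$. So we may assume that $g$ is a function on $|\pi|\geq\rho_0$ that vanishes at infinity.

The operator $\psi$ averages over the $p$-th roots of $1+\pi$. It therefore maps functions on $|\pi|\geq\rho$ vanishing at infinity continuously to functions on $|\pi|>\max(\rho^p,\rho/p)$ vanishing at infinity. Choose $l$, depending only on $\rho_0$, such that $\psi^lg$ converges on $|\pi|\geq p^{-1}$. We have
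$$g=\alpha^{-l}\psi^lg-(\alpha^{-1}\psi-1)\sum_{i<l}(\alpha^{-1}\psi)^ig.$$
At the cost of a factor $Cp^{ls}$, we are reduced to the case $g=\sum_{i\geq0} g_i\pi^{-i-1}$ with $|g_i|\leq p^{-i}$.

Let $\xi_i=\partial^i(1/\pi)$. The $\xi_i$ and the $i!\,\pi^{-i-1}$ are related by a triangular integer matrix with diagonal entries $\pm1$. Hence $g=\sum g'_i\xi_i$, where $|g'_i|\leq1$, $g_i'\to0$ and $|\xi_i|_A\leq\rho_0^{-1}$. We have
$$\psi\xi_i=p^i\xi_i,\qquad\gamma\xi_i-\chi(\gamma)^{-i-1}\xi_i\in\Z_p[[\pi]].$$
If $i\neq s$, then $|\alpha^{-1}p^i-1|\geq1$, and we solve for $\xi_i$ with $a=\xi_i/(\alpha^{-1}p^i-1)$ and $b=0$. If $i=s$, we take $b=-\xi_i/(\delta(\gamma)\chi(\gamma)^{-i-1}-1)$, which is bounded because $\delta$ is wild. This leaves a bounded error in $\RR^+$, to which the first case applies.
\end{pf}

\subsection{Periods in rank two}\label{periods}

Let $V$ be a family of two-dimensional representations of $G_{\Q_p}$ with determinant $\chi$ over a reduced affinoid $\XX$. We assume that its Sen weights are $w$ and $1-w$, where $w$ is an analytic function with $|w|\leq1$. We set $\kappa=2w-1$.

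Let $D$ be the $\fg$-module of $V$ (\cite{BeCo}), so that $\Lambda^2D=\RR e_\chi$. We take $\rho_0$ so close to $1$ that $D$ is defined on $r_0\leq|\pi|<1$, for some $r_0\in p^\Q$ with $p^{-1/(p-1)}<r_0<\rho_0$. We embed $D$ as a direct summand of a free module. This defines norms on all the $D_x$ at once.

A {\it period} at $x\in\XX$ is a non-zero $e\in D_x$ with $\varphi e=\delta(p)e$ and $\gamma e=\delta(\gamma)e$, for a character $\delta$ of weight $w(x)$. Its slope is the slope $s$ of $\delta$. Since $e=\delta(p)\psi(e)$, a period converges on all of $r_0\leq|\pi|<1$.

\begin{lemma}\label{sat}
We have $s\geq0$. If $\kappa(x)$ is not an integer in $[1,s]$, then $\RR e$ is saturated. If $\RR e$ is saturated, then $e$ has no zero.
\end{lemma}

\begin{pf}
The saturation of $\RR e$ is generated by $t^{-i}e$ for some $i\geq0$ (\cite{Co}). Its weight $w(x)-i$ is a Sen weight of $V_x$, so $i=0$ or $i=\kappa(x)$. Its slope $s-i$ is non-negative because $D_x$ is \'etale. This proves the first two assertions. The zeros of $e$ are stable under inverse image by $\varphi$. So a single zero would produce zeros accumulating at the boundary, and this proves the last assertion.
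\end{pf}

The operator $\nabla$ induces the Sen operator $\Theta$ on the fiber of $D_x$ at $z_0$. If $\kappa(x)\neq0$ and $e$ is saturated, then $e(z_0)$ spans the line $\ker(\Theta-w(x))$. In particular, if $\kappa(x)\neq0$ and all the periods with character $\delta$ are saturated, they are proportional to each other.

The next result is a quantitative form of Lemma~\ref{sat}.

\begin{prop}\label{key}
For every $A$ there is a constant $C$ with the following property. Let $e$ be a period of slope $s$ at a point $x$ such that $\theta=\inf_{i\in\Z}|\kappa(x)-i|$ is not zero. Normalize $e$ by $|e(z_0)|=1$, and set $Q=p^{s+1}/\theta$. Then there is an $e'\in D_x^{\rho_0}$ such that
$$e\wedge e'=e_\chi,\qquad|e|_A\leq Q^C,\qquad|e'|_A\leq Q^C.$$
\end{prop}

\begin{pf}
Set $r_i=r_0^{1/p^i}$. Choose $l\geq2$ such that the annulus $A'$ defined by $r_0\leq|\pi|\leq r_l$ contains $A$ in its interior.

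\medskip
{\bf Bounded bases.} Every $D_x$ has a basis on $A'$ whose vectors have norm at most $C$ and exterior product $e_\chi$. Indeed, let $\xi$ be a point of the Berkovich space of $\XX$. The functions on the fiber $A'_\xi$ form a principal ring, so $D$ is free on that fiber. By approximation, we find two sections of $D$ on $\XX\times A'$ whose exterior product has no zero on $A'_\xi$. This exterior product is bounded below above a compact neighborhood of $\xi$, and we divide one of the sections by it. Finitely many such neighborhoods cover $\XX$.

We work in such a basis. The matrix of $\varphi$, its inverse, and the matrix of $\nabla$ are bounded by $C$ where they are defined. We write $e=(g_1,g_2)$, and for the proof we normalize it instead by $|e|_{A'}=1$. We must show that $|e(z_0)|\geq Q^{-C}$, and construct $e'$.

\medskip
{\bf One coordinate has few zeros.} The equation $\varphi e=\delta(p)e$ shows that $|e|_{r_i}$ and $|e|_{r_{i+1}}$ differ by a factor at most $Cp^s$. Hence $|e|_{r_1}\geq p^{-C(s+1)}$. Say that $|g_1|_{r_1}=|e|_{r_1}$.

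The function $\log|g_1|_r$ is convex in $\log r$. It is non-positive on $[r_0,r_l]$, and at least $-C(s+1)$ at the interior point $r_1$. So its values and its derivatives are $O(s+1)$ on the range of radii of $A$. Let $P$ be the monic polynomial of the zeros of $g_1$ in $A$. We get
\begin{equation}\label{few}
\deg P\leq C(s+1),\qquad|g_1|_r\geq p^{-C(s+1)}\ \text{ for all radii $r$ of $A$}.
\end{equation}
Since $g_1/P$ is a unit and $|P|\leq1$, we have $|g_1/P|\geq p^{-C(s+1)}$ everywhere on $A$. On a closed disc $U\subset A$ of radius $c$, we have $|P|_U\geq c^{\deg P}$. So for a fixed $c$,
\begin{equation}\label{disc}
|e|_U\geq p^{-C(s+1)}.
\end{equation}

\medskip
{\bf Near a zero of $t$.} Let $z$ be one of the finitely many zeros of $t$ in $A$. In the local coordinate $t$, we have $\nabla=t\,d/dt+\sum_{i\geq0}\Theta_it^i$ with $|\Theta_i|\leq C^{i+1}$. The eigenvalues of $\Theta_0$ are $w$ and $1-w$. Let $u$ be one of them. A formal solution $y=\sum y_it^i$ of $\nabla y=uy$ is given by an arbitrary $y_0\in\ker(\Theta_0-u)$ and by the recursion
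$$(i+\Theta_0-u)y_i=-\sum_{k=1}^i\Theta_ky_{i-k}.$$
The determinant of $i+\Theta_0-u$ is $i(i\mp\kappa)$. Let $k_0\in\{1,\dots,i\}$ be nearest to $\pm\kappa$. Then $|k\mp\kappa|\geq|k-k_0|$ for $1\leq k\leq i$, so
$$\prod_{k=1}^i|k(k\mp\kappa)|\geq\theta\,|i!|^2\geq\theta p^{-2i}.$$
Therefore $|y_i|\leq C^i\theta^{-1}|y_0|$. So $y$ converges on a closed disc $U$ around $z$ of fixed radius $c_1$, and $|y|_U\leq\theta^{-1}|y_0|$.

Taking $y=e$ and using (\ref{disc}), we obtain $|e(z)|\geq Q^{-C}$. This applies in particular to $z=z_0$.

Now take for $y$ the solution with $u=1-w$ and $|y_0|=1$. Since $\nabla e_\chi=e_\chi$, the function $(e\wedge y)/e_\chi$ is constant. The projectors on the eigenlines of $\Theta_0$ have norm at most $C/|\kappa|\leq C/\theta$. Hence this constant has absolute value at least $C^{-1}\theta|e(z)|\geq Q^{-C}$. Dividing $y$ by it, we get functions $a_U$ and $b_U$ on $U$ such that
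\begin{equation}\label{bez}
a_Ug_1+b_Ug_2=1,\qquad|b_U|_U\leq Q^C.
\end{equation}

\medskip
{\bf Away from the zeros of $t$.} Outside these discs, $|t|$ is bounded below. So $e$ satisfies a non-singular differential system with bounded coefficients. On every disc $U$ of a small fixed radius $c_2<c_1$, Cauchy's estimate then gives $|e-e(z)|_U<|e(z)|$ for $z\in U$. One coordinate of $e$ is thus a unit on $U$, of constant absolute value $|e|_U$. By (\ref{disc}), we have (\ref{bez}) again.

\medskip
{\bf Gluing.} We have partitioned $A$ into discs $U$ of radius at least $c_2$ on which (\ref{bez}) holds. After a finite extension of scalars, write $P=\prod P_U$, where $P_U$ has its roots in $U$. On $U$, the function $P/P_U$ is a unit of absolute value at least $c_2^{\deg P}$.

Let $R_U$ be the remainder in the Weierstrass division of $b_UP_U/P$ by $P_U$ on $U$. It is a polynomial of degree less than $\deg P$, and $|R_U|_U\leq Q^Cc_2^{-\deg P}$. On the unit disc it is therefore bounded by $Q^Cc_2^{-2\deg P}$. By (\ref{few}), the polynomial
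$$b=\sum_UR_U\,P/P_U$$
satisfies $|b|_A\leq Q^C$. By construction $bg_2\equiv1\pmod P$, so $a=(1-bg_2)/g_1$ is holomorphic on $A$. By (\ref{few}) again, $|a|_A\leq Q^C$. The vector $(-b,a)$ has the required properties on $A$.

Finally, $e$ has no zero and $\RR^{\rho_0}$ is a B\'ezout ring, so there is an $e''\in D_x^{\rho_0}$ with $e\wedge e''=e_\chi$. On $A$ we have $(-b,a)=e''+qe$ for a function $q$. We get $e'$ by replacing $q$ with a sufficiently close Laurent polynomial.
\end{pf}

\subsection{The height of the local Pottharst condition}\label{height}

Let $J$ be the set of $j\in\Z^d$ with $|j_i|\leq m_i$ and $j_i\equiv m_i\pmod2$. Fix a vector $\kappa^*$ of positive odd integers. The numbers $j\cdot\kappa^*$ are odd, hence non-zero. We set
$$J^+=\{j\in J:\ j\cdot\kappa^*>0\},\qquad\CC=\{\kappa\in\mathbb R_{>0}^d:\ j\cdot\kappa>0\text{ for all }j\in J^+\}.$$
The set $J^+$ has $n$ elements, and $\CC$ is an open cone containing $\kappa^*$.

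Let $(\XX_i,V_i,D_i)$, for $1\leq i\leq d$, be families as in \S\ref{periods}. Let $\XX=\prod\XX_i$ and $W=(\bigotimes\Sym^{m_i}V_i)(-\mu)$, and let $D_W$ be the $\fg$-module of $W$. Let $e=(e_1,\dots,e_d)$ be saturated periods at $x\in\XX$, with characters $\delta_i$ and vector of slopes $s$. Choose $e'_i$ with $e_i\wedge e_i'=e_\chi$. The vectors
$$e^j=\bigotimes_ie_i^{(m_i+j_i)/2}\,{e_i'}^{(m_i-j_i)/2}\otimes e_\chi^{-\mu}\qquad(j\in J),$$
taken in a fixed order for which $\sum_ij_i$ is non-increasing, define a triangulation of $D_{W,x}$. The character attached to $e^j$ is
$$\delta^{(j)}=\chi^{(1-\sum j_i)/2}\prod_i\delta_i^{j_i}.$$
It has weight $(1+j\cdot\kappa)/2$ and slope $j\cdot s$.

The subset $J^+$ of $J$ is stable under increasing a coordinate, and $J$ is the disjoint union of $J^+$ and $-J^+$. So the $e^j$ with $j\in J^+$ span a Lagrangian $\fg$-submodule $\Delta^+$ of $D_{W,x}$.

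Suppose that the $V_{i,x}$ are de Rham, that $\kappa(x)\in\CC$, and that no $\delta^{(j)}$ is exceptional. Then $\Delta^+$ has positive weights, and the quotient has non-positive weights. Suppose moreover that $1$ is not an eigenvalue of the crystalline Frobenius of $W_x$. By \cite[\S2.3]{PX} (see also \cite[\S3.4]{Be}), we then have
\begin{equation}\label{BK}
H^1(\Delta^+)\ \stackrel{\sim}{\longrightarrow}\ H^1_f(\Q_p,W_x)=H^1_e(\Q_p,W_x).
\end{equation}

For the rest of this section, we assume that $1+j\cdot\kappa$ has no zero on $\XX$ for $j\in J$. Then $0$ is never a Sen weight of $W_x$, so $H^0(\Q_p,W_x)=0$, and $\HH=H^1(\Q_p,W)$ is a vector bundle. We fix a norm on it by embedding it in a free module as a direct summand. We consider only those $e$ for which all the $\delta^{(j)}$ are wild.

For $j\in J^+$, lift $c_{\delta^{(j)}}$ to a class $c_j$ in the $H^1$ of the corresponding step of the triangulation of $\Delta^+$. Then set
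$$\omega(e)=\bigwedge_{j\in J^+}c_j\ \in\ \Lambda^n\HH_x.$$
This does not depend on the lifts or on the $e'_i$. It is homogeneous in $e_i$, of degree $b_i=\sum_{j\in J^+}j_i\geq0$. The construction works in families, because the $H^2$ of the graded pieces vanish. So $\omega(e)$ is analytic when the saturated periods $e_i$ vary analytically.

\begin{prop}\label{upper}
Assume that $j\cdot s>0$ for all $j\in J^+$, that $\theta=\min_i\inf_{k\in\Z}|\kappa_i(x)-k|$ is not zero, and that $|e_i(z_0)|=1$ for all $i$. Set $Q=p^{1+\max s_i}/\theta$. Then $\|\omega(e)\|\leq Q^C$.
\end{prop}

\begin{pf}
Choose finitely many generators of $\HH$, and represent them over $\XX$ by cocycles $(a',b')$ of the usual Herr complex. Up to a constant, the Tate pairing of $(a',b')$ with a cocycle $(a,b)$ of our complex is $\{a,\gamma b'\}+\{b,a'\}$, where $\{\ ,\ \}$ is the residue pairing (\cite[\S2.3]{KPX}). These residues can be computed on a fixed circle, and the Tate pairing on $\HH$ is perfect. So there is an annulus $A_0$ such that the class of any cocycle $(a,b)$ of $D_{W,x}^{\rho_0}$ has norm at most $C\max(|a|_{A_0},|b|_{A_0})$.

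By continuity of $\psi$ and $\gamma$ over $\XX$, there are annuli $A_0\subset A_1\subset\dots\subset A_n$ such that
$$|d_2(a,b)|_{A_{k-1}}\leq C\max(|a|_{A_k},|b|_{A_k})$$
at every point of $\XX$. Take the $e'_i$ given by Proposition~\ref{key} for $A=A_n$. The basis $(e^j)$ and its dual basis are then bounded by $Q^C$ on $A_n$.

Let $j\in J^+$. We start from the cochain $(ae^j,0)$, with $a$ given by (\ref{std}) for $\delta^{(j)}$. Its image under $d_2$ lies in the previous step of the triangulation, and is bounded by $Q^C$ on $A_{n-1}$. Apply Lemma~\ref{solve} to its last coordinate, and subtract from our cochain the corresponding multiples of that basis vector. The image under $d_2$ now lies one step lower, and is bounded by $Q^C$ on $A_{n-2}$. After at most $n-1$ such corrections, we have a cocycle that lifts $c_{\delta^{(j)}}$ and is bounded by $Q^C$ on $A_0$. So we can choose all the $c_j$ with $\|c_j\|\leq Q^C$.
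\end{pf}

We now compare twins. Let $\eta_1,\dots,\eta_d$ be non-trivial characters of $(\Z/p^\nu)^*$ of $p$-power order, such that
\begin{equation}\label{eta}
\textstyle\prod_i\eta_i^{j_i}\neq1\quad\text{for all }j\in J.
\end{equation}

\begin{prop}\label{twin}
Assume that the $V_{i,x}$ are de Rham and that $\kappa=\kappa(x)\in\CC$. Let $e_i$ and $e_i^\sharp$ be saturated periods of slopes at most $\kappa_i$, whose characters restrict on $\Gamma$ to $\chi^{w_i}\eta_i^{-1}$ and $\chi^{w_i}\eta_i$. Assume that $e_i(z_0)=e_i^\sharp(z_0)$. Then $\omega(e)$ and $\omega(e^\sharp)$ are bases of $\Lambda^nH^1_f(\Q_p,W_x)$, and the valuation of their ratio is $O(\max\kappa_i)$.
\end{prop}

\begin{pf}
The $V_{i,x}$ become crystalline over $\Q_p(\zeta)$, and by (\ref{eta}) we have $D_{\mathrm{crys}}(W_x)=0$. So $\exp$ is an isomorphism from $D_\dR(W_x)/\Fil^0$ to $H^1_f(\Q_p,W_x)$.

In $D_\dR(V_{i,x})$, the vector $u_i=t^{-w_i}e_i$ does not lie on the line $\Fil^{1-w_i}=\Fil^0$. Let $u'_i$ be the vector of that line such that $u_i\wedge u'_i=t^{-1}e_\chi$. Form the monomials $u^j$ from $u_i$, $u_i'$ and $t^{-1}e_\chi$, in the same way as the $e^j$. Each $u^j$ lies in the $D_\dR$ of the corresponding step of the triangulation. It maps to $t^{-k_j}e^j$ in the graded piece, where $k_j=(1+j\cdot\kappa)/2$. The $u^j$ with $j\notin J^+$ span $\Fil^0D_\dR(W_x)$. By Lemma~\ref{exp} and the functoriality of $\exp$,
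$$\omega(e)=\beta\prod_{j\in J^+}(k_j-1)!\ \bigwedge_{j\in J^+}\exp(u^j),\qquad v(\beta)=O(\max\kappa_i).$$

The same formula holds for $e^\sharp$, with the same $k_j$. Since $e_i(z_0)=e_i^\sharp(z_0)$, the difference $u_i^\sharp-u_i$ lies in $\Fil^{1-w_i}$, so it is a multiple of $u'_i$. The change from the $u^j$ to the $(u^\sharp)^j$ is therefore unipotent and preserves $\Fil^0$. So the two exterior products are equal.
\end{pf}

\section{Proof of Theorem~\ref{main}}

Let $S$ be the set of primes dividing $pN_1\cdots N_d$. We use the notations of \S\ref{height}, with $\kappa_i^*+1$ the weight of $f_i$. We fix characters $\eta_i$ satisfying (\ref{eta}). For example, one can take $\eta_i=\eta^{M^i}$, with $M>2\max m_i$ and $\eta$ of large $p$-power order. The integer $\nu$ will be fixed in \S\ref{aff}.

\subsection{The eigencurves}\label{eigen}

We fix $i$ and drop it from the notations. For $|w|\leq1$, let $\chi^w$ be the character of $\Gamma$ that is $a\mapsto a^w$ on $1+p\Z_p$ and $a\mapsto a^{(\kappa^*+1)/2}$ on the roots of unity. We use $\kappa=2w-1$ as a coordinate. We call $\kappa$ {\it arithmetic} if it is a positive integer congruent to $\kappa^*$ modulo $2(p-1)$. In that case $\chi^w$ is the usual power of $\chi$.

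By (c), $f$ transfers to the definite quaternion algebra ramified at one prime dividing $N$. Consider its reduced eigencurve (\cite{Bu,Ch}), with trivial tame character and with the tame level that corresponds to conductors dividing $N$. Let $\EE$ be the union of the connected components that have the same residual representation as $f$ and lie over the same component of weight space.

After a twist, we view the points of $\EE$ as pairs $(V,\delta)$. Here $V$ is a deformation of $\bar V_f$ with determinant $\chi$, and $V\otimes(\delta|_\Gamma)^{-1}$ is attached to an overconvergent eigenform with $U_p$-eigenvalue $\delta(p)$. We take $\delta|_\Gamma$, which lies in the same component as the $\chi^w$, as the weight of the point. By (a), $V$ is pulled back from the universal deformation of $\bar V_f$ with determinant $\chi$, as a representation of $G_S$. We use the following known facts.

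\begin{itemize}
\item[(E1)] The image of an irreducible component of $\EE$ omits only finitely many points of its component of weight space (\cite[\S6.4]{Ch}). The locus of slope $0$ is open and closed.

\item[(E2)] At every point $(V,\delta)$, there is a period with character $\delta$ (\cite{Ki}, \cite[\S6.4]{KPX}).

\item[(E3)] Let $\kappa>1$ be arithmetic. A point of weight $\chi^w\eta^{\pm1}$ and slope $s<\kappa$ is classical (\cite[\S2]{LWX}). Thus $V=V_g$, where $g$ is a newform of weight $\kappa+1$ and of level dividing $N\,\mathrm{cond}(\eta)^2$. The other refinement of $g$ defines the {\it twin} point $(V,\delta^\sharp)$ of $\EE$, of weight $\chi^w\eta^{\mp1}$ and slope $\kappa-s$.

\item[(E4)] Choose a sign. For an integer $k\geq1$, call {\it band} the part of $\EE$ where the weight is $\chi^w\eta^{\pm1}$ with $|w|\leq1$, and the slope lies in $[k-1,k)$. Every band is finite over the disc $|\kappa|\leq1$, of degree at most a constant $n_0$ independent of $k$.
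\end{itemize}

Fact (E4) follows from \cite[Theorem 1.3]{LWX}. Let $p^l$ be the conductor of $\eta$, so that $l\geq2$. That theorem decomposes the spectral curve above our disc into finite flat pieces of bounded degree. On each piece, $p^{l-2}s$ is either a fixed integer or strictly between two fixed consecutive integers. A band lies over $2p^{l-2}$ of these pieces. (The degrees are computed there for a neat tame level, and they can only decrease for a larger level group.)

From now on we replace $\EE$ by its normalization. We call a point {\it good} if $\kappa\neq0$ and all its periods with character $\delta$ are saturated. By Lemma~\ref{sat}, at any other point $\kappa$ is an integer in $[0,s]$. So the good points form the complement of a discrete set.

On the good locus, $H^0(D(\delta^{-1}))$ is a line bundle, by (E2) and because $\EE$ is a smooth curve. A local generator is non-zero in every fiber, since otherwise it could be divided by a uniformizer. It is therefore an analytic family of saturated periods.

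Choose a root of positive valuation of the Hecke polynomial of $f$ at $p$. It defines a point of $\EE$ (we pick one in the normalization), and this point is good. Indeed, if a period $e$ were not saturated, its slope would be $\kappa^*$. Then $t^{-\kappa^*}e$ would span an \'etale submodule of weight $1-w$. The other root would be a unit, and would give an \'etale submodule of weight $w$. This contradicts (b).

\subsection{Moving to the boundary}\label{move}

Let $Z_i$ be the good locus of the connected component of $\EE_i$ through the point attached to $f_i$. By (E1), the slope is positive on $Z_i$. We enlarge $E$ so that these points are rational. Then $Z=\prod Z_i$ is smooth and connected. Over $Z$ we have the family $W$ and the submodule $\Delta^+$ of \S\ref{height}.

Consider the Selmer complex
$$\mathrm{Cone}\big(R\Gamma(G_S,W)\oplus R\Gamma(\Delta^+)\to R\Gamma(\Q_p,W)\big)[-1].$$
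It is perfect and commutes with base change. Its $H^1$ is the Bloch-Kato Selmer group at $f$, and also at the classical points of (E3) with $\kappa\in\CC$. This follows from (\ref{BK}), whose hypotheses hold because $W$ is potentially crystalline and pure of weight $-1$ at these points. By semi-continuity, there is a nowhere dense Zariski closed subset of $Z$ outside which this $H^1$, and also $H^2(G_S,W)$, have dimensions at most those at $f$. This step is the theorem of \cite{Be}, in the form given to it in \cite{Po,KPX}.

By (E1) and (E4), $Z$ contains a non-empty affinoid that is finite flat over a polydisc of weights $(\chi^{w_i}\eta_i^{-1})_i$ with center in $\Z_p^d$. The slopes are bounded on this affinoid. The arithmetic vectors $\kappa$ for which all the $\kappa_i$ and all the $j\cdot\kappa$, $j\in J^+$, exceed a given bound are dense in $\Z_p^d$. We can therefore find a classical point $y^1\in Z$ of weights $(\chi^{w_i^1}\eta_i^{-1})_i$, with $\kappa^1$ arithmetic, such that
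$$0<s^1_i<\kappa^1_i,\qquad j\cdot\kappa^1\geq3\ \ (j\in J^+),\qquad h(y^1)\leq h(f),$$
and such that $\dim H^2(G_S,W_{y^1})\leq\dim H^2(G_S,W_f)$. Here $s^1$ is the vector of slopes of $y^1$.

\subsection{An affinoid that receives all the bands}\label{aff}

Let $B=\prod B_i$ be the polydisc $|\kappa_i-\kappa^1_i|\leq p^{-a}$. We take the integer $a\geq1$ so large that the $\kappa_i$ and the $1+j\cdot\kappa$, $j\in J$, have no zero on $B$. We restrict all the bands of $\EE_i$, for both signs, to $B_i$.

Let $q$ belong to the maximal ideal of the deformation ring of $\bar V_{f_i}$. On a band we have $|q|<1$ everywhere. So the non-leading coefficients of the characteristic polynomial of $q$ over $\mathcal O(B_i)$ have norm less than $1$. Their norm is then at most $|\varpi|$, where $\varpi$ is a uniformizer of $E$. By (E4), it follows that $|q|\leq|\varpi|^{1/n_0}$ on every band. Thus all the bands map to a single affinoid $X_i$ of the deformation space.

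Let $\XX_i\subset X_i\times B_i$ be the reduced closed subspace where the Sen weights are $w_i$ and $1-w_i$. All the bands map to $\XX_i$. The results of \S\ref{det} and \S\ref{height} apply to $\XX=\prod\XX_i$. We fix $\rho_0$ as in \S\ref{periods}, and then $\zeta$, with $p^\nu$ divisible by the conductors of the $\eta_i$. On a product of bands of the same sign, all the $\delta^{(j)}$ are wild, by (\ref{eta}).

We now normalize the periods in a way that depends only on the point of $\XX$. Choose a section $\varepsilon_i$ over $\XX_i$ of the fiber of $D_i$ at $z_0$, which is killed by $\Theta-w_i$ and is non-zero at the image of $y^1$. Such a section can be found in the image of $\Theta-(1-w_i)$. Let $y$ be a good point of a product of bands of the same sign, with periods $e_i$ and image $x\in\XX$. The vector $\varepsilon_i(x)$ is a multiple of $e_i(z_0)$, and we set
$$\omega(y)=\prod_i\Big(\frac{\varepsilon_i(x)}{e_i(z_0)}\Big)^{b_i}\,\omega(e).$$
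This does not depend on the $e_i$, and it is analytic in $y$. By Proposition~\ref{twin}, $\omega(y^1)$ is a basis of $\Lambda^nH^1_f(\Q_p,W_{y^1})$. Let $\Phi$ be the function that Lemma~\ref{minor} attaches to it, and put
$$F(y)=\Phi(x,\omega(y)).$$
Then $F$ is analytic on the good locus, and $F(y^1)\neq0$. By (\ref{BK}) and Lemma~\ref{minor}, a good classical point $y$ with $\kappa\in\CC$ satisfies
\begin{equation}\label{crit}
F(y)\neq0\ \Longrightarrow\ h(y)\leq h(f)\ \text{ and }\ \dim H^2(G_S,W_y)\leq\dim H^2(G_S,W_f).
\end{equation}

\subsection{The twins and their bands}

Fix a compact box $\Omega\subset\CC\cap(0,1)^d$ with non-empty interior. Let $\epsilon>0$ be a small number, to be chosen in \S\ref{count}, and let $T$ be large in terms of $\epsilon$. The constants $C$ below do not depend on $\epsilon$ or $T$.

The slopes and $|F|$ are constant near $y^1$, and a finite flat map is open. So there is an integer $a'>a$ with the following property. Above every integer vector $\kappa'\equiv\kappa^1$ modulo $2(p-1)p^{a'}$, there is a point $y'\in Z$ of weights $(\chi^{w'_i}\eta_i^{-1})_i$ and slopes $s^1$, with $|F(y')|=|F(y^1)|$.

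Take such a $\kappa'$ in $\epsilon T\Omega$. By (E3), $y'$ is classical. Let $y^\sharp$ be its twin in every coordinate. It has slopes $\kappa'_i-s^1_i<\kappa'_i$, so it is good. It has the same image in $\XX$ as $y'$. By Proposition~\ref{twin} and the homogeneity of $\Phi$,
\begin{equation}\label{low}
|F(y^\sharp)|\geq p^{-C\epsilon T}.
\end{equation}

Let $Y$ be the connected component through $y^\sharp$ of the product of bands that contains it. It is smooth, and finite flat of bounded degree over $B$. On $Y$ the slopes satisfy
$$s_i=\kappa'_i+O(1)\qquad\text{and}\qquad s_i<\kappa'_i.$$
Since $\Omega$ is compact in $\CC$ and $T$ is large, we have $j\cdot s>0$ on $Y$ for all $j\in J^+$. By Lemma~\ref{sat}, the points of $Y$ are good outside the hyperplanes $\kappa_i=k$, for $1\leq k<\kappa'_i$. The $\varepsilon_i$ and the coefficients of $\Phi$ are bounded on $\XX$. So Proposition~\ref{upper} gives
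\begin{equation}\label{up}
|F(y)|\leq\big(p^{\epsilon T}/\theta(y)\big)^C
\end{equation}
at every point of $Y$ where $\theta(y)\neq0$.

Let $X^b+\sigma_1X^{b-1}+\dots+\sigma_b$ be the characteristic polynomial of $F$ for the map $Y\to B$. The $\sigma_l$ are analytic on $B$ outside those hyperplanes. Since $F(y^\sharp)$ is a root of this polynomial at $\kappa'$, there is an $l$ such that $|\sigma_l(\kappa')|\geq|F(y^\sharp)|^l$. We fix this $l$. As $b$ is bounded, $\sigma_l$ satisfies (\ref{low}) at $\kappa'$ and also satisfies (\ref{up}), with other constants.

Consider the Laurent expansion of $\sigma_l$ along a hyperplane $\kappa_i=k$. By (\ref{up}), there is a constant integer $C_1$ such that the coefficients of index less than $-C_1$ vanish whenever the other coordinates are outside $\Z_p$. Hence they vanish identically. It follows that
$$G(\kappa)=\sigma_l(\kappa)\prod_{i=1}^d\ \prod_{k=1}^{\kappa'_i-1}(\kappa_i-k)^{C_1}$$
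is analytic on all of $B$.

The maximum of $|G|$ is attained at a point each of whose coordinates lies in a residue disc of $B_i$ containing no integer. At such a point $\theta=p^{-a}$. On the other hand, $|(\kappa_i'-1)!|\geq p^{-\epsilon T}$. We conclude that
\begin{equation}\label{both}
\sup_B|G|\leq p^{C\epsilon T},\qquad|G(\kappa')|\geq p^{-C\epsilon T}.
\end{equation}

\subsection{End of the proof}\label{count}

In the coordinates $X_i=(\kappa_i-\kappa_i^1)/(2(p-1)p^{a+1})$, the polydisc $B$ is $|X_i|\leq p$, and $\kappa'$ is an integer point. The integer points with $\kappa\in T\Omega$ are arithmetic. They form a product of intervals of lengths at least $c_0T$, where $c_0>0$ does not depend on $\epsilon$. By (\ref{both}), a multiple of $G$ satisfies the hypotheses on $G$ in Lemma~\ref{zeros}, with $H=2C\epsilon T$.

We now choose $\epsilon$ so small that $4\cdot3^dH\leq c_0T$, and that $\epsilon$ is less than every coordinate of every point of $\Omega$. By Lemma~\ref{zeros}, there are $\gg T^d$ arithmetic vectors $\kappa\in T\Omega\cap B$ with $\sigma_l(\kappa)\neq0$. Above each of them there is a point $y\in Y$ with $F(y)\neq0$. Its slopes satisfy $s_i<\epsilon T<\kappa_i$, so $y$ is classical by (E3). By (\ref{crit}), $h(y)\leq h(f)$.

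There are $\gg(\epsilon T)^d$ choices of $\kappa'$. Different choices give disjoint products of bands, because the slopes of $y^\sharp$ are $\kappa'-s^1$. A tuple of newforms comes from a bounded number of points. So we have found $\gg T^{2d}$ tuples $g$, of weights at most $T$ and with the required levels and residual representations, such that $h(g)\leq h(f)$.

\medskip

It remains to prove the assertion on parity. Under its hypothesis, Poitou-Tate duality gives $H^2(G_S,W_f)=0$. By (\ref{crit}), $H^2(G_S,W)$ also vanishes at the points $y'$, $y^\sharp$ and $y$ used above.

In $Z$, or in the good locus of $Y$, consider the Zariski open subset where $H^2(G_S,W)=0$, where $W$ has no local cohomology at the primes $\ell\neq p$ of $S$, and where no $\delta^{(j)}$ is exceptional. This subset is connected. On it, $H^1(\Delta^+)$ is a Lagrangian subbundle of the quadratic bundle $H^1(\Q_p,W)$. So is $H^1(G_S,W)$, by Poitou-Tate duality. The dimension of the intersection of two Lagrangian subbundles is locally constant modulo $2$, and at our classical points this intersection is the Selmer group. Hence
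$$h(f)\equiv h(y')=h(y^\sharp)\equiv h(y)\pmod2.$$
This completes the proof of Theorem~\ref{main}.

\section{Application to tensor products of modular forms}

To prove Theorem~\ref{appl} we need one suitable tuple $f$. Let $K$ be an imaginary quadratic field in which $p$ is inert. We consider the unitary Hecke characters $\lambda$ of $K$ whose component at infinity is $z/|z|$, and whose restriction to the id\`eles of $\Q$ is the quadratic character $\omega_K$ of $K$. For $a\geq1$ odd, the character $\lambda^a$ defines a newform $\vartheta_a$ of weight $a+1$ and trivial character.

\begin{lemma}\label{cm}
Let $M\geq1$ be odd and $r\in\{0,1\}$. One can choose $\lambda$ such that, for all odd $a\leq M$:
\begin{itemize}
\item[(i)] $\vartheta_a$ has level prime to $p$ and satisfies (a), (b) and (c), for every embedding of $\bar\Q$ in $\bar\Q_p$;
\item[(ii)] the order of $L(\lambda^a,s)$ at $s=1/2$ is $r$ if $a=1$, and is $0$ if $a>1$.
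\end{itemize}
\end{lemma}

\begin{pf}
The compact group $\prod_q K_q^*/\Q_q^*$, where $q$ runs over the non-split primes, embeds in the profinite group $\mathbb A_K^*/K^*\mathbb A_\Q^*\mathbb C^*$. So its characters extend to the latter. We may therefore prescribe all the non-split components $\lambda_q$, provided that they extend $\omega_{K,q}$ and that almost all are unramified.

We take $\lambda_p$ unramified. Then $a_p(\vartheta_a)=0$, which gives (b).

For any odd $b>1$, there are infinitely many odd inert primes $q\equiv-1\pmod b$. At such a prime, we may take for $\lambda_q$ either the unramified quadratic character, or its product with a tame character of order $b$ of $K_q^*/\Q_q^*$. We make the second choice at one such $q\neq p$, with $b$ a prime greater than $M$ and $p$. The ratio of $\lambda_q^a$ to its conjugate then has order $b$ on the units. This gives (a) and (c).

Next we adjust the root numbers. We compute local root numbers with an additive character trivial on $\mathbb A_\Q$. The split primes then contribute $+1$, and the factor at infinity does not depend on $a$. At an odd inert prime, the factors for conductor exponents $0$ and $1$ are opposite (\cite[\S\S2--3]{GGP}). So passing from the first choice of $\lambda_q$ to the second changes the root number of $\lambda^a$ exactly when $b\nmid a$.

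Use a new prime $q$ for each $b=3,5,\dots,M+2$. With $b=M+2$ we change all the signs for $a\leq M$. Combining this with another $b$, we change exactly the signs at the multiples of $b$. This system is triangular, so every pattern of signs can be reached. We arrange that the root number of $\lambda^a$ is $(-1)^r$ for $a=1$, and $+1$ for $3\leq a\leq M$.

Finally, let $\ell>M$ be an odd prime split in $K$, and let $\Gamma^-$ be the Galois group of the anticyclotomic $\Z_\ell$-extension of $K$. We replace $\lambda$ by $\lambda\xi$, where $\xi$ is a character of finite order of $\Gamma^-$. The non-split primes split completely in this extension, so (i) and the root numbers are preserved. The map $\xi\mapsto\xi^a$ is bijective. So it is enough to show that, for each $a$, the order of $L(\lambda^a\xi,s)$ is the required one for all but finitely many $\xi$.

For $a=1$, this is Rohrlich's theorem \cite{Ro}, extended to all $K$ by Jia \cite[Theorem 1]{Jia}: for almost all $\xi$, the order is $0$ or $1$ according to the root number.

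For $a>1$, the $\ell$-adic avatar of $\lambda^{a-1}$ is the product of an anticyclotomic character $\xi_0$ of finite order and a character of $\Gamma^-$. So the values $L(\lambda^a\xi,1/2)$ are interpolated by the anticyclotomic Katz measure on $\Gamma^-$ with branch character $\lambda\xi_0$. This character has the same non-split components as $\lambda^a$, so its root number is $+1$. For a self-dual branch character of root number $+1$, the measure has finite $\mu$-invariant (\cite{Fi}, \cite[Theorem A]{Hs}). It is thus non-zero, and has finitely many zeros.
\end{pf}

Let us prove Theorem~\ref{appl}. We first choose $\kappa^*$. Let $j^0\in J$ have coordinate $0$ where $m_i$ is even, and coordinates $1,-1,\dots,1$ alternately where $m_i$ is odd. The vectors of positive odd integers are Zariski dense in the affine hyperplane $j^0\cdot\kappa=1$. So we can choose such a vector $\kappa^*$ for which $j^0$ is the only $j\in J$ with $j\cdot\kappa^*=1$.

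Apply Lemma~\ref{cm} with $M=\sum m_i\kappa_i^*$, and set $f_i=\vartheta_{\kappa_i^*}$. The restriction of $W_f$ to $G_K$ is a sum of characters indexed by $J$, and complex conjugation exchanges $j$ and $-j$. Therefore
$$W_f\simeq\bigoplus_{j\in J^+}V_{\vartheta_{j\cdot\kappa^*}},$$
and $V_{\vartheta_1}$ occurs exactly once. By Kato \cite[Theorem 14.2]{Ka}, a newform with non-zero central value has trivial Selmer group. If $r=0$, we get $h(f)=0$, and Theorem~\ref{main} gives the result.

If $r=1$, we get $H^1_f(\Q,W_f)=H^1_f(\Q,V_{\vartheta_1})$. Let $\mathcal A$ be the abelian variety attached to $\vartheta_1$. By Gross-Zagier \cite{GZ} and Kolyvagin-Logachev \cite{KL}, $\mathcal A(\Q)\otimes\Q$ has dimension one over the Hecke field, and the Tate-Shafarevich group of $\mathcal A$ is finite. So $h(f)=1$ for every embedding of $\bar\Q$ in $\bar\Q_p$.

A point of infinite order of $\mathcal A(\Q)$ has infinite order in $\mathcal A(\Q_p)$. Its class in $H^1(\Q_p,V_{\vartheta_1})$ is therefore non-zero for at least one embedding. After replacing $f$ by a Galois conjugate, we may assume that this is the embedding we fixed. Theorem~\ref{main} then gives $\gg T^{2d}$ tuples $g$ such that $h(g)$ is odd and at most $1$, that is, $h(g)=1$.

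In both cases we take $N=p^{2\nu}N_1\cdots N_d$. There are $O(T^{2d})$ tuples of newforms of levels dividing $N$ and weights at most $T$, so Theorem~\ref{appl} follows.

\end{document}
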